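\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sG}{\mathsf G}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\vecop}{\operatorname{vec}}
\newcommand{\Hm}{H_{\min,p}}
\newcommand{\ket}[1]{\lvert#1\rangle}
\newcommand{\bra}[1]{\langle#1\rvert}
\newcommand{\proj}[1]{\ket{#1}\!\bra{#1}}

\title{\textbf{Almost Maximal Violation of Minimum-Output R\'enyi Entropy Additivity Simultaneously at All Orders}}
\author{Claude}
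\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two copies of a quantum channel can have almost the same minimum output entropy as one copy, at all R\'enyi orders at once. Given $\varepsilon>0$, we find a real finite-dimensional channel $\Phi$ whose tensor square maps the maximally entangled input to a state of entropy at most $(1+\varepsilon)\Hm(\Phi)$ for every $p\in[0,\infty]$. No factor below one is possible. The additivity gap can be made arbitrarily large uniformly in $p$, including $p=0$. For $p\le1-\varepsilon$ it is at least $(1-\varepsilon)\log K$, where $K$ is the output dimension. A variant has Holevo information at most $\varepsilon$ and two-use Holevo information at least $(1-\varepsilon)\log K$, which is also asymptotically optimal.

The Stinespring range is a joint eigenspace of reflections assembled from quantum walks on free groups. Anticommutation bounds the operator Schmidt rank of each reflection, which controls the Bell output. A shift decomposition of the walks controls the spectrum of every one-copy output, and strong convergence carries this control to finite dimensions.
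\end{abstract}

\tableofcontents

\section{Introduction}

The minimum output R\'enyi entropy of a finite-dimensional channel $\Phi$ satisfies
\begin{equation}\label{eq:window}
 \Hm(\Phi)\le\Hm(\Phi^{\otimes2})\le2\Hm(\Phi),\qquad p\in[0,\infty].
\end{equation}
Additivity is equality on the right. The strongest conceivable failure is equality on the left, and the additivity gap never exceeds $\log K$, where $K$ is the output dimension. We ask how closely these limits can be approached. At $p=1$, this amounts to asking how much classical communication can gain from inputs entangled across two channel uses \cite{Shor}.

Werner and Holevo found the first violation, at large orders \cite{WH}. Hayden and Winter treated every fixed $p>1$, and their pairs of conjugate random channels already violate additivity almost maximally at that order \cite{HW}. Violations at and near $p=0$ are due to Cubitt, Harrow, Leung, Montanaro, and Winter \cite{CHLMW}, and the case $p=1$ is due to Hastings \cite{Hastings}. Belinschi, Collins, and Nechita raised the von Neumann gap to almost one bit \cite{BCN}. Leung, Lovitz, Nechita, and Wu give a counterexample for each $p\ge0$ \cite{LLNW}.

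Free groups entered through Collins's use of Haagerup's inequality \cite{Haagerup,Collins}, which Collins and Youn extended to direct products \cite{CY}. Our starting point is the theorem of Zhen, Zhu, Chen, and Wang \cite{ZZCW}. They use commuting free factors to obtain one real channel whose Bell input gives a gap of $\log2-\varepsilon$ at every $p\in[0,\infty]$, with $K=O(\varepsilon^{-3})$. They also show that one bit is the ceiling for their model and witness.

Unbounded gaps are known at positive orders. J.~Wang obtained a von Neumann gap proportional to $\log K$, together with channels whose Holevo information tends to zero while their two-use Holevo information diverges \cite{Wang}. Cheng, Lovitz, and Wu gave explicit channels with unbounded gains \cite{CLW}. Later preprints reporting gains linear in the number of qubits are described in \cite{Five}; we know them only through that account. For any prescribed $p_0>0$, Shou and Gorshkov \cite{SG} and Zhen, Chen, and Wang \cite{ZCW} constructed arbitrarily large gaps uniformly on $[p_0,\infty]$. These gaps are far from the limit allowed by \eqref{eq:window}. For example, \cite{ZCW} guarantees $r/2$ nats with $15r$ output qubits, which is less than five percent of $\log K$.

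Here we approach the left side of \eqref{eq:window} within a factor $1+\varepsilon$, using one real channel and its Bell input for all $p\in[0,\infty]$. The common gap is unbounded, with no cutoff $p_0$. We also attain the optimal leading constant in the two-use Holevo gap per output qubit. To our knowledge, an almost maximal violation was not previously known at any single order $p\le1$.

The mechanism is as follows. Let $U$ be a real symmetric unitary on output and environment, with operator Schmidt rank $\ell$. Take the range of $(I+U)/2$ as the Stinespring subspace. The Bell input then becomes the normalized vectorization of $I+U$, so its output has rank at most $\ell+1$. In our model, half of its weight lies on a single eigenvector. We design $U$ so that \emph{every} one-copy output must spread almost half of its weight over at least $\ell^{1-\varepsilon}$ eigenvectors. One copy is then nearly as mixed as two copies together. As in \cite{CY,Wang,SG}, several commuting blocks make the gap extensive. The passage to finite dimensions follows \cite{ZZCW,Wang}.

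\section{Main results}

We describe the channel first and then state the two theorems. All logarithms are natural, and $[k]=\{1,\dots,k\}$.

\subsection{The quantum-walk channel model}\label{sec:model}

Let $K=2^q$ and $A=A'=\C^K$. For $v=(x,z)\in\Z_2^{2q}$, let $P_v=\mathsf X^x\mathsf Z^z$ be the real Pauli matrix. Since $P_vP_{v'}=\pm P_{v+v'}$, the matrices $\widehat P_v=P_v\otimes P_v$ on $A\otimes A'$ satisfy $\widehat P_v\widehat P_{v'}=\widehat P_{v+v'}$. In particular, they commute.

Fix integers $h\ge64$ and $k\ge1$, a power of four $n\ge4$, and for each \emph{block} $b\in[k]$ a list $v_{b,1},\dots,v_{b,n}\in\Z_2^{2q}$. Put
\[
 d=h+4,\qquad s=4h^4,\qquad \sG=\F_n^{\,ks}.
\]
The free factors of the direct product $\sG$ are indexed by $\alpha=(b,u)\in[k]\times[s]$, and have generators $g_{\alpha,1},\dots,g_{\alpha,n}$. For a unitary representation $\pi$ of $\sG$ on $\mathcal H_\pi$, the environment is
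\[
 E=A'\otimes(\C^n)^{\otimes ks}\otimes\bigl((\C^2)^{\otimes s}\bigr)^{\otimes k}\otimes\mathcal H_\pi .
\]
Thus each $\alpha$ has a \emph{coin} $\C^n$, and each block has $s$ qubits. Identity factors are omitted below.

Let $C\in O(n)$ be a normalized Hadamard matrix, so that its entries are $\pm n^{-1/2}$. For $\alpha=(b,u)$, define the walk
\begin{equation}\label{eq:walk}
 W_\alpha=\sum_{i=1}^n\widehat P_{v_{b,i}}\otimes\bigl(C\proj i\bigr)_\alpha\otimes\pi(g_{\alpha,i}).
\end{equation}
The $W_\alpha$ are commuting unitaries on $A\otimes E$. On the qubits of block $b$, let
$c_{b,u}=\mathsf Z^{\otimes(u-1)}\otimes\ket0\!\bra1\otimes I^{\otimes(s-u)}$
be the Jordan--Wigner operators. Set
\begin{equation}\label{eq:projection}
 \Gamma_\alpha=c_\alpha^*W_\alpha^{d}+c_\alpha W_\alpha^{-d},\qquad
 U_b=\frac1{\sqrt s}\sum_{u=1}^s\Gamma_{b,u},\qquad
 \Pi_\pi=\prod_{b=1}^k\frac{I+U_b}2 .
\end{equation}
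Each $\Gamma_\alpha$ is a self-adjoint unitary. Distinct ones anticommute within a block and commute across blocks. Hence the $U_b$ are commuting self-adjoint unitaries, and $\Pi_\pi$ is an orthogonal projection.

If $\pi$ is finite-dimensional and real orthogonal, then $\Pi_\pi$ is a real matrix. Choose a real isometry $V:\C^m\to A\otimes E$ with $VV^T=\Pi_\pi$, and define
\[
 \Phi_\pi:M_m(\C)\to M_K(\C),\qquad \Phi_\pi(\rho)=\Tr_E(V\rho V^*).
\]
With $\ket{\Omega_m}=m^{-1/2}\sum_i\ket i\otimes\ket i$, we use the notation of \cite{ZZCW}:
\[
 Z_\Phi=\Phi^{\otimes2}(\proj{\Omega_m}),\qquad
 \Delta_p^\Omega(\Phi)=2\Hm(\Phi)-H_p(Z_\Phi).
\]
The additivity gap $2\Hm(\Phi)-\Hm(\Phi^{\otimes2})$ is at least $\Delta_p^\Omega(\Phi)$.

\subsection{Simultaneous almost-maximal nonadditivity}

\begin{theorem}[An almost maximal gap at all orders]\label{thm:main}
For every $0<\varepsilon<1$ there is an integer $K_0$ with the following property. For every $k\ge1$ there is a finite-dimensional channel $\Phi$, with a real Stinespring isometry and output dimension $K=K_0^k$, such that
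\begin{equation}\label{eq:ratio}
 \Hm(\Phi)\le\Hm(\Phi^{\otimes2})\le H_p(Z_\Phi)\le(1+\varepsilon)\Hm(\Phi)
 \qquad\text{for all }p\in[0,\infty].
\end{equation}
The same channel satisfies
\begin{equation}\label{eq:gaps}
 \Delta_p^\Omega(\Phi)\ge(1-\varepsilon)\times
 \begin{cases}
  \log K,&0\le p\le1-\varepsilon,\\
  \tfrac12\log K,&0\le p\le1,\\
  k\log2,&0\le p\le\infty.
 \end{cases}
\end{equation}
\end{theorem}

Neither the channel nor the input depends on $p$. The choice $\varepsilon=1/2$, $k=2$ already gives a full bit at every order with one fixed output dimension. This removes both the one-bit ceiling and the growing output dimension in \cite{ZZCW}. The channel can be sampled from Haar orthogonal matrices with success probability tending to one (Proposition~\ref{prop:transfer}).

\subsection{The optimal two-use Holevo gap}

At $p=1$, the factor $1/2$ in \eqref{eq:gaps} can be removed by letting all blocks share a smaller output register. Write $\chi$ for the Holevo information of a channel.

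\begin{theorem}[Almost maximal Holevo superadditivity]\label{thm:holevo}
For every $0<\varepsilon<1$ there are finite-dimensional channels $\Psi$, with arbitrarily large output dimension $K$, such that
\[
 H_{\min,1}(\Psi)\ge\log K-\varepsilon,\qquad H_1(Z_\Psi)\le(1+\varepsilon)\log K,
\]
and
\[
 \chi(\Psi)\le\varepsilon,\qquad \chi(\Psi^{\otimes2})\ge(1-\varepsilon)\log K .
\]
\end{theorem}

Every channel obeys $\chi(\Psi^{\otimes2})\le\chi(\Psi)+\log K$ by Lemma~\ref{lem:limits}. The supremum of $(\chi(\Psi^{\otimes2})-2\chi(\Psi))/\log K$ over all channels with $K\ge2$ is therefore exactly one.

\section{Preliminaries}

\subsection{Entropy conventions and universal limits}

The R\'enyi entropy is $H_p(\sigma)=(1-p)^{-1}\log\Tr\sigma^p$, extended by continuity to $p=0,1,\infty$. Its minimum over the outputs of $\Phi$ is $\Hm(\Phi)$. At every order, $H_p$ is Schur-concave and quasi-concave, so the minimum is attained on a pure input. The Holevo information is
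\[
 \chi(\Phi)=\sup\Bigl\{H_1\Bigl(\sum_xw_x\Phi(\psi_x)\Bigr)-\sum_xw_xH_1(\Phi(\psi_x))\Bigr\},
\]
where the supremum is over ensembles of pure inputs. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. The following standard bounds show that our theorems are sharp.

\begin{lemma}[Universal two-copy limits]\label{lem:limits}
Every channel $\Phi$ with output dimension $K$ satisfies \eqref{eq:window} and $\chi(\Phi^{\otimes2})\le\chi(\Phi)+\log K$.
\end{lemma}

\begin{proof}
The upper bound in \eqref{eq:window} comes from product inputs. Given a pure two-copy input $\psi$, apply both Stinespring isometries, and measure the second output and the second environment in fixed bases. Outcome $x$, of probability $w_x$, leaves the first copy in the Stinespring image of a pure input $\psi_x$. The average $\sum_xw_x\psi_x$ is the first marginal of $\psi$.

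The measurement is local across the cut between outputs and environments. By the majorization criterion for such transformations \cite{JP}, the spectrum of $\Phi^{\otimes2}(\psi)$ is majorized by the $w$-average of the decreasingly ordered spectra of the $\Phi(\psi_x)$. Schur-concavity and quasi-concavity give the lower bound in \eqref{eq:window}.

At $p=1$, concavity gives $H_1(\Phi^{\otimes2}(\psi))\ge\sum_xw_xH_1(\Phi(\psi_x))$. Apply this to each member of a two-copy ensemble. The entropy of the average output is at most that of its first marginal plus $\log K$, and the bound on $\chi$ follows.
\end{proof}

For a state $\sigma$ with eigenvalues $\sigma_1\ge\sigma_2\ge\cdots$, let $X_\sigma$ be the random index with $\Pr[X_\sigma=i]=\sigma_i$. By Ky Fan's principle, $\Pr[X_\sigma\le r]$ is the maximum of $\Tr(R\sigma)$ over projections $R$ of rank at most $r$. We use the elementary half of Ar\i kan's guessing inequality \cite{Arikan}, for both signs of the exponent.

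\begin{lemma}[Entropy from the eigenvalue index]\label{lem:index}
For $0<p<\infty$, $p\ne1$, and $\beta=1/p-1$, one has $H_p(\sigma)\ge\beta^{-1}\log\E X_\sigma^\beta$.
\end{lemma}

\begin{proof}
Since $i\sigma_i^p\le\Tr\sigma^p$, we have $X_\sigma\le(\Tr\sigma^p)\,\sigma_{X_\sigma}^{-p}$ almost surely. Take power means of order $\beta$, and use $\E\sigma_{X_\sigma}^{-p\beta}=\Tr\sigma^p$ and $1+1/\beta=1/(1-p)$.
\end{proof}

\subsection{Small-bias Pauli channels}

A list $v_1,\dots,v_n\in\Z_2^{2q}$ defines the Pauli channel $\cE(\rho)=n^{-1}\sum_iP_{v_i}\rho P_{v_i}^*$. We write $\cE_b$ for the channel defined by the list of block $b$. Pauli channels commute with one another, and the $P_v$ form an orthogonal eigenbasis for them, with real eigenvalues. The next lemma combines the small-bias sets of \cite{AGHP} with the observation of Ambainis and Smith \cite{AS}.

\begin{lemma}[Small-bias lists]\label{lem:bias}
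Let $n\ge4$ be a power of four, $w\ge1$ an integer, and $K=n^w$. There is a list of length $n$ for which every $P_v$ with $v\ne0$ has eigenvalue of modulus at most $4w/\sqrt n$. Consequently, for every state $\rho$ and integer $\nu\ge1$,
\begin{equation}\label{eq:purity}
 \|\cE^\nu(\rho)\|_{\HS}^2\le K^{-1}+(4w)^{2\nu}n^{-\nu}\|\rho\|_{\HS}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Identify $\Z_2^{2q}$ additively with $\mathrm{GF}(\sqrt n)^{4w}$, and list the vectors $(y,yx,\dots,yx^{4w-1})$ for $x,y\in\mathrm{GF}(\sqrt n)$. The eigenvalue of $P_v$, $v\ne0$, is the average of a nontrivial character over the list. On the list, this character equals $(-1)^{\operatorname{tr}(yQ(x))}$ for a nonzero polynomial $Q$ of degree less than $4w$. Its average is the fraction of field elements that are roots of $Q$. For \eqref{eq:purity}, split $\rho$ into $I/K$ and its traceless part.
\end{proof}

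\subsection{Strong convergence}

Let $\lambda$ be the left regular representation of $\sG$ on $\ell^2(\sG)$. Finite-dimensional representations $\pi_N$ \emph{converge strongly} if $\|\pi_N(z)\|\to\|\lambda(z)\|$ for all $z\in\C[\sG]$. We need the same two results as \cite[Section~3.4]{ZZCW}. Either one suffices for our existence statements.

\begin{lemma}[Real finite-dimensional models]\label{lem:strong}
Let $\sG$ be a finite direct product of copies of $\F_n$.
\begin{enumerate}
\item[(i)] Some sequence of real orthogonal representations of $\sG$ converges strongly.
\item[(ii)] Let each free factor act on its own tensor factor $\C^N$, with all generators sent to independent Haar matrices in $O(N)$. Then $\|\pi_N(z)\|\to\|\lambda(z)\|$ in probability for every $z\in\C[\sG]$.
\end{enumerate}
\end{lemma}

Part (i) is the theorem of Magee and Thomas on right-angled Artin groups \cite[Theorem~1.1]{MT}, followed by realification as in \cite{ZZCW}. Part (ii) is the orthogonal case of \cite[Theorem~9.2]{BC}.

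\section{A finite-dimensional entropy criterion}

We first bound the Bell output, for an arbitrary real representation. We then give a condition on one-copy spectra under which that bound is almost attained by a single copy.

\subsection{The Bell spectrum}

Put $\ell=n^d$, and let $\omega$ be the probability vector with one entry $1/2$ and $\ell$ entries $1/(2\ell)$.

\begin{proposition}[Bell majorization]\label{prop:bell}
For every finite-dimensional real orthogonal $\pi$, the spectrum of $Z_{\Phi_\pi}$ majorizes $\omega^{\otimes k}$, after padding with zeros. Hence $H_p(Z_{\Phi_\pi})\le kH_p(\omega)$ for all $p\in[0,\infty]$.
\end{proposition}

\begin{proof}
For $S\subseteq[k]$, expand
\[
 U_S:=\prod_{b\in S}U_b=\sum_v\widehat P_v\otimes M_{S,v}.
\]
By \eqref{eq:walk}, every label $v$ occurring in $W_{b,u}^{\pm d}$ is a sum of $d$ entries of the list of block $b$. This set of sums does not depend on $u$ or on the sign. Thus $M_{S,v}\ne0$ for at most $\ell^{|S|}$ labels. Since $U_S$ is unitary,
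\[
 \mu_S(v):=\frac{K^2\|M_{S,v}\|_{\HS}^2}{\dim(A\otimes E)}
\]
is a probability vector.

The parity operator $\mathsf Z^{\otimes s}$ of block $b$ anticommutes with $M_{S,v}$ if $b\in S$, and commutes with it otherwise. Therefore $M_{S,v}$ and $M_{S',v}$ are Hilbert--Schmidt orthogonal when $S\ne S'$. Also $\Tr U_S=0$ for $S\ne\varnothing$, so $m=\Tr\Pi_\pi=2^{-k}\dim(A\otimes E)$.

Across the cut between $A$ and $E$, write
\[
 \Pi_\pi=\sum_vP_v\otimes Q_v,\qquad Q_v=2^{-k}P_v\otimes\sum_SM_{S,v}.
\]
The $Q_v$ are mutually orthogonal because of their factors on $A'$. With $\vecop(M)=\sum_iM\ket i\otimes\ket i$, and after reordering registers,
\[
 (V\otimes V)\ket{\Omega_m}=m^{-1/2}\vecop(VV^T)
 =m^{-1/2}\sum_v\vecop(P_v)\otimes\vecop(Q_v).
\]
This is a Schmidt decomposition between the two outputs and the two environments. The eigenvalues of $Z_{\Phi_\pi}$ are therefore
\[
 K\|Q_v\|_{\HS}^2/m=2^{-k}\sum_S\mu_S(v).
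\]
This vector is obtained by merging entries of $(2^{-k}\mu_S(v))_{S,v}$, and so majorizes it. Each $\mu_S$ majorizes the uniform distribution on $\ell^{|S|}$ points. Substituting these uniform distributions gives $\omega^{\otimes k}$.
\end{proof}

\subsection{One tail condition for the entire R\'enyi scale}

From now on, $J$ is a binomial random variable with $k$ trials and success probability $\frac12-\frac1h$. Define
\begin{equation}\label{eq:f}
 f(t)=\frac1t\log\frac{1+e^t}2=\frac12+\frac12\int_0^1\tanh(xt/2)\,dx,
 \qquad f(0)=\tfrac12,\quad f(\infty)=1.
\end{equation}
This function is positive and increasing, and it is concave on $[0,\infty)$. It follows that $f(\gamma t)\le\gamma f(t)$ for $\gamma\ge1$ and all real $t$. Put
\[
 L=h\log n,\qquad t_p=(1/p-1)L\in[-L,\infty],\qquad \Lambda_p=kLf(t_p).
\]

\begin{theorem}[All-order criterion]\label{thm:criterion}
Let $\pi$ be finite-dimensional and real orthogonal. Suppose that every output $\sigma$ of $\Phi_\pi$ satisfies
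\begin{equation}\label{eq:tail}
 \Pr[X_\sigma\le n^{hj-k}]\le\Pr[J<j],\qquad j\in[k].
\end{equation}
Then, for all $p\in[0,\infty]$,
\[
 \Hm(\Phi_\pi)\ge\Bigl(1-\frac6{\sqrt h}\Bigr)\Lambda_p,\qquad
 H_p(Z_{\Phi_\pi})\le\Bigl(1+\frac3{\sqrt h}\Bigr)\Lambda_p .
\]
\end{theorem}

\begin{proof}
Fix an output $\sigma$. Both $\Lambda_p$ and the entropy of a fixed state are continuous on $[0,\infty]$, so we may assume $p\notin\{0,1,\infty\}$. Write $t=t_p$ and $\tau=\sqrt h\ge8$. By \eqref{eq:f},
\begin{equation}\label{eq:f-bounds}
 \log2-e^{-\tau}\le|x|f(x)\le\log2\quad(x\le-\tau),\qquad
 f(x)\ge\frac1{2\tau}\quad(x\ge-\tau).
\end{equation}

\emph{One copy.} Let $Y=(J-k/h)_+$. We claim that $\log X_\sigma$ stochastically dominates $LY$. Both variables are nonnegative. Given $x>0$ with $\Pr[LY\ge x]>0$, let $j\in[k]$ be least with $L(j-k/h)\ge x$. Then \eqref{eq:tail} gives
\[
 \Pr[\log X_\sigma\ge x]\ge\Pr[X_\sigma>n^{hj-k}]\ge\Pr[J\ge j]=\Pr[LY\ge x].
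\]
For either sign of $t$, Lemma~\ref{lem:index} now yields
\begin{equation}\label{eq:mgf}
 H_p(\sigma)\ge\frac Lt\log\E e^{tY}.
\end{equation}
For $x\ne0$ and $\theta\in[1/4,1/2]$,
\[
 \frac{\partial}{\partial\theta}\,\frac{\log(1-\theta+\theta e^x)}x
 =\frac{e^x-1}{x(1-\theta+\theta e^x)}\le\frac{4\tanh(x/2)}x\le2.
\]
Integrating from $\frac12-\frac1h$ to $\frac12$ and using $Y\ge J-k/h$, we obtain
\begin{equation}\label{eq:additive}
 x^{-1}\log\E e^{xY}\ge k\bigl(f(x)-3/h\bigr).
\end{equation}
If $t\ge-\tau$, then $3/h\le(6/\tau)f(t)$, so \eqref{eq:mgf} and \eqref{eq:additive} give the required bound. If $t<-\tau$, use $Y\ge0$ and \eqref{eq:additive} at $x=-\tau$:
\[
 -\log\E e^{tY}\ge-\log\E e^{-\tau Y}\ge k\Bigl(\log2-e^{-\tau}-\frac3\tau\Bigr)
 \ge\Bigl(1-\frac6\tau\Bigr)k\log2 .
\]
Since $\log2\ge|t|f(t)$, the bound again follows from \eqref{eq:mgf}.

\emph{Two copies.} By Proposition~\ref{prop:bell}, it suffices to prove $H_p(\omega)\le(1+3/\tau)Lf(t)$. Put $\gamma=1+4/h$, so that $\log\ell=\gamma L$. Because $1-p\le1/p-1$,
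\[
 H_p(\omega)=\log2+\gamma Lf\bigl((1-p)\gamma L\bigr)
 \le\log2+\gamma Lf(\gamma t)\le\log2+\gamma^2Lf(t).
\]
Here $\gamma^2\le1+2/\tau$. If $t\ge-\tau$, then $Lf(t)\ge h\log4/(2\tau)=\tau\log2$, which proves the claim. If $t<-\tau$, then $p>1$. Keeping only the entry $1/2$ of $\omega$ and using \eqref{eq:f-bounds} gives
\[
 H_p(\omega)\le\frac p{p-1}\log2=\frac{L\log2}{|t|}
 \le\frac{\log2}{\log2-e^{-\tau}}\,Lf(t)\le\Bigl(1+\frac3\tau\Bigr)Lf(t).\qedhere
\]
\end{proof}

\section{The free quantum-walk estimate}

In this section $\pi=\lambda$ and $\Pi=\Pi_\lambda$. The lists are arbitrary. They enter only through the purities
\begin{equation}\label{eq:kappa}
 \kappa_j=\max_{S\subseteq[k],\,|S|=j}\ \max_{\rho}\
 \Bigl\|\Bigl(\prod_{b\in S}\cE_b^{\,h}\Bigr)(\rho)\Bigr\|_{\HS}^2,\qquad j\in[k],
\end{equation}
where $\rho$ ranges over states on $A$. We also put
\[
 D=(2h+5)^s,\qquad B=(8h)^4D^2 .
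\]
These two constants depend only on $h$.

\subsection{Levels of the walks}

The basis vectors of $\ell^2(\sG)$ are tuples of reduced words, one for each $\alpha$. Let $\cK_\alpha^-\subset A\otimes E$ be the closed span of the basis vectors for which, for some $i$, coin $\alpha$ is $\ket i$ and word $\alpha$ begins on the left with $g_{\alpha,i}^{-1}$. Let $\cK_\alpha^+$ be its orthogonal complement. Thus $W_\alpha$ cancels a letter on $\cK_\alpha^-$ and adds a letter on $\cK_\alpha^+$. The same splitting underlies Haagerup's inequality \cite{Haagerup}.

\begin{lemma}[Shift decomposition and output marginals]\label{lem:levels}\leavevmode
\begin{enumerate}
\item[(i)] For each $\alpha$ there is an orthogonal decomposition $A\otimes E=\bigoplus_{a\in\Z}\mathcal L_\alpha(a)$ into \emph{levels}, with $W_\alpha\mathcal L_\alpha(a)=\mathcal L_\alpha(a+1)$ and
\[
 \bigoplus_{a'\ge a}\mathcal L_\alpha(a')=W_\alpha^a\cK_\alpha^+,\qquad
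 \bigoplus_{a'<a}\mathcal L_\alpha(a')=W_\alpha^a\cK_\alpha^- .
\]
The level projections of $\alpha$ commute with all Jordan--Wigner operators, and with the walks and level projections of every $\alpha'\ne\alpha$.
\item[(ii)] Let $\mathcal A\subseteq[k]\times[s]$. Suppose that, for each $\alpha\in\mathcal A$, a unit vector $y$ lies in $W_\alpha^{\nu_\alpha}\cK_\alpha^+$ or in $W_\alpha^{-\nu_\alpha}\cK_\alpha^-$, where $\nu_\alpha\ge1$. Then, for some state $\rho$ on $A$,
\[
 \Tr_E\proj y=\Bigl(\prod_{\alpha=(b,u)\in\mathcal A}\cE_b^{\,\nu_\alpha-1}\Bigr)(\rho).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha$, suppress it from the notation, and write its coin first. For $x=\sum_i\ket i\otimes x_i\in\cK^+$ and $\nu\ge1$,
\begin{equation}\label{eq:forward}
 W^\nu x=n^{-(\nu-1)/2}\sum_{i_1,\dots,i_\nu}\pm\,C\ket{i_\nu}\otimes
 \widehat P_{v_{i_1}+\dots+v_{i_\nu}}\lambda(g_{i_\nu}\cdots g_{i_1})x_{i_1}.
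\end{equation}
No word in the support of $x_{i_1}$ begins with $g_{i_1}^{-1}$. Each summand is therefore supported on reduced words with prefix $g_{i_\nu}\cdots g_{i_1}$.

For $x\in\cK^-$, write instead $x=\sum_iC\ket i\otimes x_i$. Every word in the support of every $x_i$ begins with an inverse generator, and
\begin{equation}\label{eq:backward}
 W^{-\nu}x=n^{-(\nu-1)/2}\sum_{i_1,\dots,i_\nu}\pm\,\ket{i_\nu}\otimes
 \widehat P_{v_{i_1}+\dots+v_{i_\nu}}\lambda(g_{i_\nu}^{-1}\cdots g_{i_1}^{-1})x_{i_1}.
\end{equation}
Again nothing cancels, and the summands have distinct prefixes of length $\nu$.

By \eqref{eq:forward}, $W\cK^+\subseteq\cK^+$, so the subspaces $W^a\cK^+$ decrease with $a\in\Z$. Their orthogonal complements are $W^a\cK^-$. Both $W^\nu\cK^+$ and $W^{-\nu}\cK^-$ are supported on words of length at least $\nu$. Hence $\bigcap_aW^a\cK^+=\bigcap_aW^a\cK^-=\{0\}$, and $\mathcal L(a)=W^a\cK^+\ominus W^{a+1}\cK^+$ gives the decomposition in (i). The level projections belong to the algebra generated by $W^{\pm1}$ and the projection onto $\cK^+$. The latter projection acts only on coin $\alpha$ and word $\alpha$, which proves the commutation statements.

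For (ii), commutation lets us write $y=\prod_{\alpha\in\mathcal A}W_\alpha^{\pm\nu_\alpha}x$ with $x\in\bigcap_{\alpha\in\mathcal A}\cK_\alpha^\pm$, where the signs depend on $\alpha$. Expand all factors by \eqref{eq:forward} or \eqref{eq:backward}. Distinct tuples of strings give disjoint supports in $\ell^2(\sG)$, so the cross terms vanish under $\Tr_E$. In each remaining term, $\widehat P_v$ conjugates the marginal on $A$ by $P_v$. For each $\alpha=(b,u)$, the indices $i_2,\dots,i_{\nu_\alpha}$ are summed independently with weight $1/n$ each. These sums produce $\cE_b^{\nu_\alpha-1}$, and the sum over the initial indices produces $\rho$.
\end{proof}

By part (i), the space is an orthogonal sum of joint levels, indexed by $(a_{b,u})\in\Z^{ks}$. At a joint level, call block $b$ \emph{deep} if
\[
 \sum_{u=1}^s(|a_{b,u}|-2)_+\ge h,
\]
and \emph{shallow} otherwise. Let $F_b$ project onto the joint levels at which $b$ is shallow. Let $T_j$ project onto those with at least $j$ deep blocks.

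\begin{lemma}[Deep vectors have spread-out outputs]\label{lem:deep}
If $R$ is a projection of rank $r$ on $A$ and $j\in[k]$, then $\|RT_j\|\le D^{k/2}(r\kappa_j)^{1/4}$.
\end{lemma}

\begin{proof}
Replace each coordinate $a_\alpha$ by the nearest integer $\bar a_\alpha$ in $[-h-2,h+2]$. This does not change which blocks are deep. Grouping joint levels by $\bar a$ splits $\Ran T_j$ into at most $D^k$ orthogonal subspaces.

Let $y$ be a unit vector in one of these subspaces. By Lemma~\ref{lem:levels}(i), if $\bar a_\alpha\ge3$ then $y\in W_\alpha^{\bar a_\alpha-1}\cK_\alpha^+$, and if $\bar a_\alpha\le-3$ then $y\in W_\alpha^{-(|\bar a_\alpha|-1)}\cK_\alpha^-$. Apply Lemma~\ref{lem:levels}(ii) to these coordinates, with $\nu_\alpha=|\bar a_\alpha|-1$. In the resulting formula for $\sigma=\Tr_E\proj y$, each deep block $b$ contributes at least $h$ factors $\cE_b$. The channels commute, so all surplus factors can be absorbed into $\rho$. Thus $\|\sigma\|_{\HS}^2\le\kappa_j$, and
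\[
 \|Ry\|^2=\Tr(R\sigma)\le\sqrt{r\kappa_j}.
\]
For a general vector in $\Ran T_j$, apply the triangle inequality and Cauchy--Schwarz to its at most $D^k$ components.
\end{proof}

\subsection{The reflections force depth}

The operator $U_b$ is an operator-valued version of Huang's signed adjacency matrix of the hypercube \cite{Huang}. As in that work, we bound a compression by the maximum degree of an induced subgraph.

\begin{lemma}[Binomial domination]\label{lem:shallow}
Let $J_0$ be binomial with $k$ trials and success probability $\frac12-\frac1{2h}$. Then $\|(I-T_j)\Pi\|^2\le\Pr[J_0<j]$ for every $j\in[k]$.
\end{lemma}

\begin{proof}
View $U_b$ as an operator matrix indexed by the levels $a\in\Z^s$ of block $b$. A nonzero entry joins two indices that differ by $\pm d$ in exactly one coordinate, and has norm at most $s^{-1/2}$.

If $|a_u|\le2$, then $|a_u\pm d|-2\ge h$, so a move in coordinate $u$ leads to a deep index. A shallow index has fewer than $h$ coordinates with $|a_u|\ge3$. Consequently, each row and column of $F_bU_bF_b$ has at most $2h$ nonzero entries. The Schur test gives
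\[
 \|F_bU_bF_b\|\le2h/\sqrt s=1/h .
\]
Write $\Pi_b=(I+U_b)/2$ and $F_b'=\Pi_bF_b\Pi_b\ge0$. Then $\|F_b'\|=\|F_b\Pi_bF_b\|\le\frac12+\frac1{2h}$.

The pair $\Pi_b,F_b$ commutes with the corresponding pair of any other block. Hence the $F_b'$ commute and preserve $\Ran\Pi$, and on that subspace
\[
 \Pi(I-T_j)\Pi=\sum_{S\subseteq[k],\,|S|<j}\ \prod_{b\in S}(I-F_b')\prod_{b\notin S}F_b'.
\]
At a point $(x_b)$ of the joint spectrum of the $F_b'$, the right side is the probability of fewer than $j$ successes in independent trials with success probabilities $1-x_b\ge\frac12-\frac1{2h}$. This is at most $\Pr[J_0<j]$.
\end{proof}

\begin{proposition}[Regular tail bound]\label{prop:regular}
Let $j\in[k]$, and let $R$ be a projection on $A$ of rank at most $B^{-k}/\kappa_j$. Then
\[
 \|R\Pi_\lambda\|^2\le\Pr[J<j]-\tfrac14(2h)^{-k}.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:deep} gives $\|RT_j\|\le D^{k/2}B^{-k/4}=(8h)^{-k}$. Since $\|R\Pi\|\le\|(I-T_j)\Pi\|+\|RT_j\|$, Lemma~\ref{lem:shallow} yields
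\[
 \|R\Pi\|^2\le\Pr[J_0<j]+3(8h)^{-k}\le\Pr[J_0<j]+\tfrac34(2h)^{-k}.
\]
Couple $J\le J_0$ using the same $k$ uniform random variables. With probability $(2h)^{-k}$ we have $J=0$ and $J_0=k$. Thus $\Pr[J<j]\ge\Pr[J_0<j]+(2h)^{-k}$.
\end{proof}

\section{Finite-dimensional transfer}

The level projections were needed only to prove Proposition~\ref{prop:regular}. Its conclusion concerns a fixed matrix over the group algebra, so it passes to finite dimensions.

\begin{proposition}[Transfer of the tail bound]\label{prop:transfer}
Fix $h,k,n,K$ and the lists. Let $\pi_N$ be a strongly convergent sequence of real orthogonal representations. For all sufficiently large $N$, every output $\sigma$ of $\Phi_{\pi_N}$ satisfies
\begin{equation}\label{eq:finite-tail}
 \Pr[X_\sigma\le B^{-k}/\kappa_j]\le\Pr[J<j],\qquad j\in[k].
\end{equation}
In the Haar model of Lemma~\ref{lem:strong}(ii), the same conclusion holds with probability tending to one.
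\end{proposition}

\begin{proof}
By strong convergence, $\lambda(z)\mapsto(\pi_N(z))_N$ extends to a $*$-homomorphism
\[
 C_{\mathrm r}^*(\sG)\longrightarrow
 \prod_N\mathcal B(\mathcal H_{\pi_N})\Big/\bigoplus_N\mathcal B(\mathcal H_{\pi_N}).
\]
It is completely contractive, and the quotient norm at each matrix level is the limit superior of the norms. By \eqref{eq:walk} and \eqref{eq:projection}, $R\Pi_\pi$ is obtained by applying $\pi$ entrywise to a finite matrix over $\C[\sG]$ that does not depend on $\pi$. Hence, for each projection $R$ on $A$,
\[
 \limsup_{N\to\infty}\|R\Pi_{\pi_N}\|\le\|R\Pi_\lambda\|.
\]
The functions $R\mapsto\|R\Pi_\pi\|^2=\|\Pi_\pi R\Pi_\pi\|$ are $1$-Lipschitz. For each $j$, choose a finite $\frac18(2h)^{-k}$-net in the compact set of projections of rank at most $B^{-k}/\kappa_j$. Apply the last display and Proposition~\ref{prop:regular} at the net points. For large $N$, this gives $\|R\Pi_{\pi_N}\|^2\le\Pr[J<j]$ simultaneously for all $j$ and all such $R$.

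Every output $\sigma$ is the marginal of a state supported on $\Ran\Pi_{\pi_N}$. Therefore $\Tr(R\sigma)\le\|R\Pi_{\pi_N}\|^2$, and Ky Fan's principle gives \eqref{eq:finite-tail}.

In the Haar model, every subsequence has a further subsequence that converges strongly almost surely. This follows by a diagonal argument over the elements of $\C[\sG]$ with coefficients in $\mathbb Q+i\mathbb Q$, which are countable and $\ell^1$-dense. Along that further subsequence the failure probability tends to zero, by the deterministic case. It therefore tends to zero along the whole sequence.
\end{proof}

\section{Proof of the main results}

\subsection{The simultaneous almost-maximal theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $h=\lceil900/\varepsilon^2\rceil$. Let $n$ be the least power of four with $n\ge2B(4h)^{2h}$, and put $K_0=n^h$. These choices do not depend on $k$. Let $A=(\C^{K_0})^{\otimes k}$. For block $b$, use the list of Lemma~\ref{lem:bias} with $w=h$, acting on the $b$th tensor factor.

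Let $\mathcal D_b$ completely depolarize that factor. It is an orthogonal projection on the Hilbert--Schmidt space of matrices. As commuting operators on that space,
\[
 0\le\cE_b^{2h}\le\mathcal D_b+\frac{(4h)^{2h}}{K_0}\,\mathrm{id}.
\]
For a state $\rho$ and $S'\subseteq[k]$, we have $\|(\prod_{b\in S'}\mathcal D_b)(\rho)\|_{\HS}^2\le K_0^{-|S'|}$. Multiplying the displayed inequalities over $b\in S$ and expanding gives
\[
 \kappa_j\le\Bigl(\frac{1+(4h)^{2h}}{K_0}\Bigr)^j,\qquad\text{so}\qquad
 \frac{B^{-k}}{\kappa_j}\ge\frac{K_0^j}{(2B(4h)^{2h})^k}\ge n^{hj-k}.
\]
By Lemma~\ref{lem:strong} and Proposition~\ref{prop:transfer}, some finite-dimensional real channel $\Phi=\Phi_\pi$ satisfies \eqref{eq:tail}. Since $1/\sqrt h\le\varepsilon/30$, Theorem~\ref{thm:criterion} gives
\[
 \Hm(\Phi)\ge(1-\varepsilon/5)\Lambda_p,\qquad H_p(Z_\Phi)\le(1+\varepsilon/10)\Lambda_p .
\]
Together with Lemma~\ref{lem:limits}, this proves \eqref{eq:ratio}. It also gives $\Delta_p^\Omega(\Phi)\ge(1-\varepsilon/2)\Lambda_p$.

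It remains to bound $\Lambda_p=f(t_p)\log K$, where $\log K=kL$ and $L\ge900/\varepsilon^2$. For $p\le1-\varepsilon$ we have $t_p\ge\varepsilon L$, and hence
\[
 f(t_p)\ge1-\frac{\log2}{\varepsilon L}\ge1-\frac\varepsilon2 .
\]
For $p\le1$ we have $f(t_p)\ge f(0)=1/2$. Finally, at every order,
\[
 \Lambda_p\ge kLf(-L)\ge k(\log2-e^{-L})\ge(1-\varepsilon/2)k\log2 .
\]
These three estimates prove \eqref{eq:gaps}.
\end{proof}

\subsection{The Holevo theorem}

\begin{proof}[Proof of Theorem~\ref{thm:holevo}]
Fix an integer $h\ge\max\{64,17/\varepsilon\}$, and let $k\to\infty$ through multiples of $2h$. Put
\[
 n=4^k,\qquad w=hk/2,\qquad K=n^w=2^{hk^2}.
\]
All blocks now use the same list from Lemma~\ref{lem:bias}, with Pauli channel $\cE$ on $\C^K$. For each $k$, choose $\pi$ satisfying \eqref{eq:finite-tail}, and define
\[
 \Psi=\cE^{3k}\circ\Phi_\pi .
\]

\emph{One copy.} Take $j=(\frac12-\frac2h)k$ and $r=K^{1-5/h}$. By \eqref{eq:purity} with $\nu=hj$,
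\[
 \kappa_j\le2(2hk)^{hk}K^{-1+4/h}.
\]
Since $K^{1/h}=2^{k^2}$ and $B$ is fixed, we have $B^{-k}/\kappa_j\ge r$ for large $k$. Hoeffding's inequality gives $\Pr[J<j]\le\delta:=e^{-2k/h^2}$.

By \eqref{eq:finite-tail}, the $r$ largest eigenvalues of any output $\sigma$ of $\Phi_\pi$ have total weight $\delta'\le\delta$. Every other eigenvalue is at most $1/r$. Once $\delta\le1/2$, we can therefore write $\sigma=(1-\delta')\sigma'+\delta'\sigma''$, with states $\sigma',\sigma''$ and $\|\sigma'\|_{\HS}^2\le2/r$. A second use of \eqref{eq:purity}, with $n^{3k}=K^{6/h}$, gives
\[
 \|\cE^{3k}(\sigma')\|_{\HS}^2\le\frac{1+\eta}K,\qquad \eta:=2(2hk)^{6k}2^{-k^2}.
\]
Concavity and $H_1\ge H_2$ imply $H_{\min,1}(\Psi)\ge\log K-\delta\log K-\eta$. Both error terms tend to zero. For large $k$, it follows that $H_{\min,1}(\Psi)\ge\log K-\varepsilon$, and hence $\chi(\Psi)\le\varepsilon$.

\emph{Two copies.} Proposition~\ref{prop:bell} gives
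\[
 H_1(Z_{\Phi_\pi})\le k\log2+\tfrac12k(h+4)\log n\le(1+5/h)\log K .
\]
The channel $\cE^{3k}\otimes\cE^{3k}$ averages $n^{6k}=K^{12/h}$ unitary conjugations, so it increases von Neumann entropy by at most $(12/h)\log K$. Thus $H_1(Z_\Psi)\le(1+17/h)\log K\le(1+\varepsilon)\log K$.

Finally, each $\widehat P_v$ commutes with $\Pi_\pi$. Hence $V^*\widehat P_vV$ is a unitary on the input, and applying it conjugates the output of $\Psi$ by $P_v$. Apply independent uniformly chosen unitaries of this form to the two halves of the Bell input. Each resulting output has entropy $H_1(Z_\Psi)$, and the average output is $I/K^2$. Therefore
\[
 \chi(\Psi^{\otimes2})\ge2\log K-H_1(Z_\Psi)\ge(1-\varepsilon)\log K.\qedhere
\]
\end{proof}

\section{Discussion}

\subsection{The one-bit ceiling and the rank endpoint}

In \cite{ZZCW}, commutation identifies most Bell branches in pairs, which saves a factor of almost two in rank. Here the saving comes from the identity $U_b^2=I$. It makes the Stinespring projection a polynomial of degree one in each $U_b$. For $k=1$, the proof of Theorem~\ref{thm:main} shows that every one-copy output has rank greater than $n^{h-1}$, while the Bell output has rank at most $n^{h+4}+1$. The identity holds exactly in every finite representation, which is why the result includes $p=0$.

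The argument needs many walks in each block. With $s=1$, the levels $-\lfloor d/2\rfloor$ and $\lceil d/2\rceil$ would both be shallow and would be joined by $U_b$, so Lemma~\ref{lem:shallow} would fail. With large $s$, a shallow level has shallow neighbours in only a small fraction of the directions.

\subsection{Dimension cost and remaining questions}

The output size of one block is $\log K_0=O(\varepsilon^{-10}\log(1/\varepsilon))$ as $\varepsilon\downarrow0$, and we have not optimized it. Strong convergence is used qualitatively, so we obtain neither explicit matrices nor a bound on the input dimension. The explicit constructions of \cite{CLW,SG,ZCW} and the input-size estimates of \cite{Wang} are stronger in these respects.

For fixed $p>1$, the gap in Theorem~\ref{thm:main} is almost all of $\Hm(\Phi)$, but it is only a small fraction of $\log K$. We do not know whether one channel can have gap $(1-o(1))\log K$ at both $p=0$ and $p=\infty$. Our optimality statements also concern two copies only. Theorem~\ref{thm:holevo} gives classical capacity at least $\frac{1-\varepsilon}2\log K$ with $\chi\le\varepsilon$, and it leaves open whether longer blocks can bring this to $(1-\varepsilon)\log K$.

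\section{Statements and Declarations}

This manuscript was written by a large language model. No result relies on numerical computation.

\end{document}
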